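\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Vol}{\operatorname{Vol}}\newcommand{\Li}{\operatorname{Li}}
\newcommand{\cv}{\operatorname{cv}}\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\i}{\sqrt{-1}}
\newcommand{\bl}{\mathbf l}\newcommand{\bz}{\mathbf z}\newcommand{\bv}{\mathbf v}
\newcommand{\sT}{\mathsf T}\newcommand{\sF}{\mathsf F}\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}\newcommand{\sM}{\mathsf M}\newcommand{\sS}{\mathsf S}
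\newcommand{\sy}{\mathsf y}\newcommand{\ep}{\epsilon}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}
\begin{document}
\title{The generalized volume conjecture for two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $K$ be any hyperbolic two-bridge knot and $p$ a positive integer. For all small complex $u$ we determine the asymptotics of the $N$-dimensional colored Jones polynomial of $K$ at $\exp\bigl((u+2p\pi\i)/N\bigr)$. The answer involves the Chern--Simons invariant, the adjoint Reidemeister torsion, and the $p$-dimensional colored Jones polynomial at the dual argument. For $p=1$ and $\Re u>0$ this proves the generalized volume conjecture for $K$. For $\Re u\le0$ it shows how the conjectured formula must be corrected.
\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset S^3$ be a hyperbolic knot, and let $J_N(K;q)$ be its $N$-dimensional colored Jones polynomial, with value $1$ on the unknot. The volume conjecture \cite{Kas,MM} predicts that $|J_N(K;e^{2\pi\i/N})|$ has exponential growth rate $\Vol(K)/2\pi$. Gukov \cite{Guk} proposed that moving $2\pi\i$ to a nearby complex number should deform the hyperbolic structure.

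To make this precise, let $\rho_u$ be the deformation of the holonomy representation in which the meridian and the preferred longitude have eigenvalues $e^{u/2}$ and $-e^{v(u)/2}$ on a common eigenvector. Here $v$ is odd and $\Im v'(0)>0$. Let $\cv(K)\in\C/\pi^2\Z$ be the complex volume, whose imaginary part is $\Vol(K)$, and put
\[
 S_u:=\cv(K)+u\pi\i+\frac12\int_0^uv(s)\,ds .
\]
In terms of the Chern--Simons invariant, $S_u=\operatorname{CS}_{u,v(u)}(\rho_u)+u\pi\i+uv(u)/4$. Let $T_u$ be the cohomological adjoint Reidemeister torsion of $\rho_u$ associated with the meridian \cite{Por}. It is defined up to sign, and for the figure-eight knot it is $2/\sqrt{(2\cosh u+1)(2\cosh u-3)}$. We write
\[
 \Psi_N(u,\xi):=\frac{\sqrt{-\pi}}{2\sinh(u/2)}\,T_u^{1/2}\left(\frac N\xi\right)^{1/2}\exp\left(\frac{S_u}{\xi}N\right).
\]

\begin{conj}[Generalized volume conjecture \cite{GM,Mu1}]\label{conj}
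For small $u\notin\pi\i\mathbb Q$ and $\xi=u+2\pi\i$, we have $J_N(K;e^{\xi/N})\sim\Psi_N(u,\xi)$ as $N\to\infty$.
\end{conj}

For the figure-eight knot, H.~Murakami and Yokota \cite{MY} found the exponential growth rate. Murakami \cite{Mu1} proved the full formula for real $u$ with $0<u<\operatorname{arccosh}(3/2)$. He then discovered that an extra factor $J_p(K;e^{4\pi^2N/\xi})$ appears when $\xi=u+2p\pi\i$ \cite{Mu2}, and he treated the endpoint of the interval \cite{Mu3} and other ranges of $\xi$ \cite{Mu4}. We know of no published proof of Conjecture~\ref{conj} for any other hyperbolic knot. For the stevedore knot, \cite{Mu3} gives numerical evidence. More is known at $u=0$: see \cite{Oh1,OY,Oh2} for knots with at most seven crossings, and \cite{CZ,JM} for twist knots and double twist knots.

We treat all hyperbolic two-bridge knots, all small complex $u$, and all $p$.

\begin{thm}\label{thm:main}
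Let $K$ be a hyperbolic two-bridge knot. One can fix a representative of $\cv(K)$, the sign of $T_u$, and a holomorphic branch of $T_u^{1/2}$ with the following property. For each positive integer $p$ there are $\varepsilon,C>0$ such that, with $\xi:=u+2p\pi\i$ and $\tilde q:=e^{4\pi^2N/\xi}$, the following hold as $N\to\infty$.
\begin{enumerate}
\item Uniformly for $|u|\le\varepsilon$ and $|\Re u|\ge C/N$,
\[
 J_N(K;e^{\xi/N})\sim(1-\tilde q^{-p})\,J_p(K;\tilde q)\,\Psi_N(u,\xi).
\]
\item Uniformly for $|u|\le\varepsilon$ and $|\Re u|\le C/N$,
\[
 J_N(K;e^{\xi/N})/\Psi_N(u,\xi)-(1-\tilde q^{-p})\,J_p(K;\tilde q)\to0 .
\]
\end{enumerate}
\end{thm}

Note that $\tilde q\to\infty$ if $\Re u>0$, that $\tilde q\to0$ if $\Re u<0$, and that $-\tilde q^{-p}\Psi_N(u,\xi)=\Psi_N(-u,\xi)$. This gives the first three parts of the next corollary. The last part follows from (ii) by Cauchy's estimate on $|u|=C/N$.

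\begin{cor}
Let $K$ be a hyperbolic two-bridge knot, $u$ small, and $\xi=u+2\pi\i$.
\begin{enumerate}
\item If $\Re u>0$, then the formula of Conjecture~\ref{conj} holds.
\item If $\Re u<0$, then $J_N(K;e^{\xi/N})\sim\Psi_N(-u,\xi)$.
\item If $\Re u=0$ and $u\ne0$, then $J_N(K;e^{\xi/N})=(1+o(1))\Psi_N(u,\xi)+\Psi_N(-u,\xi)$. The two terms have the same size, so the formula of Conjecture~\ref{conj} fails.
\item $J_N(K;e^{2\pi\i/N})\sim(\i T_0/2)^{1/2}N^{3/2}\exp\bigl(N\cv(K)/2\pi\i\bigr)$.
\end{enumerate}
\end{cor}

\begin{rem}
The theorem is local in $u$. It does not reach the affine representations studied in \cite{Mu3}, and it says nothing about knots of higher bridge number. Conventions for $J_N$ in the literature differ by a mirror image; we orient $S^3$ so that the tetrahedra of Appendix~\ref{sec:A} are positive.
\end{rem}

Our state sum has $c-3$ variables, where $c$ is the crossing number, and this causes two problems. The first is to show that the geometric saddle point dominates without estimating Fourier coefficients knot by knot. We use Poisson summation to compare $q=e^{2\pi\i/t}$ with $q=e^{2\pi\i/(t+1)}$. The result is a linear recursion in $t$ whose limiting eigenvalues are governed by volumes, so volume rigidity gives a spectral gap. The second problem is to find the coefficient of the dominant solution, which a priori might vanish. We express it as a Wronskian, and evaluate the Wronskian on a shifted sum in which all tetrahedra are regular.

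Both steps are inspired by the matrix-valued modularity and the quadratic relations of Garoufalidis and Zagier \cite{GZ}, and by the evaluation of state integrals at rational points \cite{GK}. The second entry of our Wronskian is a truncated integral of Andersen--Kashaev type \cite{AK}, which we estimate by convexity as in \cite{BGP}. At $u=0$ our potential function is that of Yokota \cite{Yok}, and its Hessian was related to $T_0$ by Ohtsuki and Takata \cite{OT}. The geometric input is the theorem of Gu\'eritaud and Futer \cite{GF}.

Section~\ref{sec:dilog} prepares the quantum dilogarithm and Section~\ref{sec:sum} the state sum. The two problems are solved in Sections~\ref{sec:Poisson} and \ref{sec:saddle}, and Section~\ref{sec:CS} identifies $S_u$ and $T_u$. Two geometric propositions are proved in Appendices~\ref{sec:A} and \ref{sec:B}. Appendix~\ref{sec:C} returns to the stevedore knot.

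\section{Quantum dilogarithm}\label{sec:dilog}
For $\Re\tau>0$ put $h:=2\pi\i\tau$, $q:=e^h$ and $\tilde q:=e^{-2\pi\i/\tau}$. We write
\[
 (y)_k:=\prod_{j=0}^{k-1}(1-yq^j),\qquad\lambda_k:=(-1)^kq^{k(k+1)/2},\qquad n:=N-1,\qquad x:=q^N .
\]
Let $D$ be the Bloch--Wigner function. It is continuous on $\C\cup\{\infty\}$ and vanishes on $\R\cup\{\infty\}$. We use Faddeev's quantum dilogarithm \cite{Fad} in the form
\[
 \Phi(s):=\exp\left(\frac14\int_\R\frac{e^{(\tau-1)y}(1-e^{2sy})}{y\sinh y\,\sinh\tau y}\,dy\right),
\]
where the path passes above $0$. With $z:=e^{2\pi\i s}$, it has the following standard properties (see \cite{AK,GK,Oh1}):
\begin{gather}
 \Phi(s)=(1-z)\Phi(s-\tau),\qquad\Phi(s+1)=(1-e^{2\pi\i s/\tau})\Phi(s),\qquad\Phi(0)=1,\label{eq:fe}\\
 \Phi(s)=\left(-\frac h{2\pi}\right)^{-1/2}(1-z)^{1/2}e^{(\pi^2/6-\Li_2(z))/h}(1+O(h)),\label{eq:asy}\\
 \log|\Phi(s)|=D(z)/2\pi+\Re s\,\log|1-z|\qquad\text{if }\tau=1.\label{eq:one}
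\end{gather}
In \eqref{eq:asy}, $\tau\to0$ with $|\arg\tau|$ small, and $s$ lies in a compact subset of $0<\Re s<1$.

Put $\mathcal C:=\Z_{\ge0}+\Z_{\ge0}\tau$, and let $\mathcal P(s)$ be the reciprocal of Barnes' double gamma function with periods $1,\tau$. It is entire of order two, with zero set $-\mathcal C$. The function $\Phi(s)$ is $\mathcal P(1-s)/\mathcal P(s+\tau)$ times the exponential of a quadratic polynomial.

\begin{defn}
A \emph{factor} $f(k)=f(k;q,N)$ is a product of integer powers of
\[
 (q)_\ell,\quad\lambda_\ell\qquad(\ell=k,\ N+k,\ n-k,\ N+n-k)
\]
and of constants $\lambda_{eN+e'}$ with $e,e'\in\Z$. We extend it by zero outside its \emph{support}, which is $0\le k<N$. If only $\ell=k$ occurs, we also allow the support $0\le k<2N$. The sum of the exponents of the $(q)_\ell$ is denoted by $\deg f$.

For $w\in\C$, the \emph{interpolation} $\hat f(s)$ is obtained by replacing $(q)_\ell$ with $\Phi(\hat\ell)$ and $\lambda_\ell$ with $e^{\pi\i\hat\ell(\hat\ell+\tau-1)/\tau}$. Here $\hat\ell$ is obtained from $\ell$ by the linear substitution $(k,N,1)\mapsto(s,w,\tau-1)$.
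\end{defn}

\begin{lem}\label{lem:factor}
Let $f$ be a factor, and put $\sigma:=2\pi\i s$ and $u:=2\pi\i w$.
\begin{enumerate}
\item Let $\tau\notin\R$ and $w=N\tau-\tilde N$ for a positive integer $\tilde N$. If $k$ and $m$ lie in the respective supports, then $f(k;q,N)=\hat f(k\tau-m)f(m;\tilde q,\tilde N)$.
\item There is a rational function $R_f$ with $f(k)/f(k-1)=R_f(q^k,x)$ on the support, and $\hat f(s)/\hat f(s-\tau)=R_f(z,e^u)$.
\item In the situation of \eqref{eq:asy} with $u$ small,
\[
 \hat f(s)=(-h/2\pi)^{-(\deg f)/2}a_f(\sigma,u)\,e^{U_f(\sigma,u)/h}(1+O(h)),
\]
where $e^{\partial U_f/\partial\sigma}=R_f$, and $a_f^2/R_f$ is $\pm$ an integer power of $e^u$.
\item Let $\nu_f\in\Z$ be the order of the pole of $R_f(z,1)$ at $z=1$. If $(\tau,w)=(1,0)$, then $\hat f(0)=1$ and $\log|\hat f(s)|=-\nu_fD(z)/2\pi+\Re s\,\log|R_f(z,1)|$.
\end{enumerate}
\end{lem}
\begin{proof}
All statements are multiplicative. For $(q)_\ell$ they follow from \eqref{eq:fe}--\eqref{eq:one}, and for $\lambda_\ell$ by expanding the exponent.
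\end{proof}

We call $U_f$ the \emph{potential} of $f$. At $u=0$ the four $\lambda_\ell$ have the same potential, and constants have potential in $4\pi^2\Z$. The inversion formula for $\Li_2$ gives the potentials
\begin{equation}\label{eq:pot}
\begin{aligned}
 \pi^2/6-\Li_2(z)&\quad\text{for}\quad(q)_k,\ (q)_{N+k},\ \lambda_k/(q)_{n-k},\\
 \pi^2/6-\Li_2(1/z)&\quad\text{for}\quad(q)_{n-k},\ (q)_{N+n-k},\ \lambda_k/(q)_k .
\end{aligned}
\end{equation}

The next lemma turns Lemma~\ref{lem:factor}~(i) into a convolution with an entire kernel.

\begin{lem}\label{lem:kernel}
For $(\tau,w)$ near $(1,0)$ there is an entire function $\Xi_f(s)$, holomorphic in $(\tau,w)$ and uniformly $O(e^{-|s|^4/2})$ in each horizontal strip, with the following properties.
\begin{enumerate}
\item If $\tau\notin\R$ and $w=N\tau-\tilde N$, then for every $m\in\Z$
\[
 f(m;\tilde q,\tilde N)=\sum_{k\in\Z}\Xi_f(k\tau-m)f(k;q,N).
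\]
\item Let $(\tau,w)=(1,0)$ and $\eta\in\C^\times$. If $z=1$ or $\eta=R_f(z,1)$, then
\[
 \Bigl|\sum_{j\in\Z}\Xi_f(s+j)\eta^j\Bigr|=e^{\nu_fD(z)/2\pi}|\eta|^{-\Re s}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
The zeros and poles of $\hat f$ lie in the sets
\begin{equation}\label{eq:cones}
 jw-\tau-\mathcal C,\qquad jw+1+\mathcal C\qquad(j\in\Z,\ |j|\le2).
\end{equation}
For a large integer $M$ put
\[
 \Omega(s):=e^{-s^4}\prod_{|j|\le2}\bigl(\mathcal P(s+\tau-jw)\,\mathcal P(jw+1-\tau-s)\bigr)^M .
\]
Let $\Gamma$ be the union of the two rays from $-1/2$ with directions $e^{\pm\pi\i/4}$, oriented upward. It separates the zeros $jw-\tau-\mathcal C$ from the zeros $jw+1-\tau+\mathcal C$, and $1/\Omega$ decays rapidly on it. The function
\[
 \Theta(s):=\frac{\Omega(s)}{2\pi\i}\int_\Gamma\frac{d\zeta}{\Omega(\zeta)(\zeta-s)},
\]
defined to the left of $\Gamma$, continues to the right as $1$ plus the same expression. So $\Theta$ is entire, $\Theta$ is divisible by $\Omega$ on the left, and $\Theta-1$ is divisible by $\Omega$ on the right.

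Put $\Xi_f(s):=(\Theta(s)-\Theta(s-\tau))/\hat f(s)$. For large $M$ it is entire and vanishes on \eqref{eq:cones}. After the common factors are cancelled, all functions involved other than $e^{-s^4}$ and $e^{-(s-\tau)^4}$ are $O(e^{C|s|^3})$. This gives the decay.

Let the support be $0\le k<jN$. If $m$ is outside its support, every $k\tau-m$ in (i) belongs to \eqref{eq:cones}. Otherwise Lemma~\ref{lem:factor}~(i) makes the sum telescope to $f(m;\tilde q,\tilde N)$ times $\Theta((jN-1)\tau-m)-\Theta(-\tau-m)=1$.

In (ii), if $z\ne1$ the sum telescopes to $1/\hat f(s)$, and Lemma~\ref{lem:factor}~(iv) applies. If $z=1$, use $\Xi_f(j)=\delta_{j0}$ for $j\in\Z$.
\end{proof}

\begin{lem}\label{lem:size}
Let $\tau=1/t$. If $t\to\infty$ with $|\Im t|\ge1$, and $N/t$ tends to a positive integer, then uniformly on the support
\[
 \log|f(k)|=\frac{\nu_f|t|}{2\pi}D(e^{2\pi\i k/|t|})+o(|t|).
\]
\end{lem}
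\begin{proof}
Since $\arg t\to0$, we have $\log|\lambda_\ell|=o(|t|)$. The sum $\log|(q)_\ell|=\sum\log|1-q^j|$ is a Riemann sum for $\int_0^s\log|1-e^{2\pi\i y}|\,dy=-D(z)/2\pi$. Near a singular point $j\approx m|t|$, $m\in\Z$, the number $|t||1-q^j|$ is at least a constant times $|j-mt|\ge\max(1,|j-m\Re t|)$. Hence the terms are uniformly integrable.
\end{proof}

\section{The colored Jones polynomial}\label{sec:sum}
Theorem~\ref{thm:main} for the mirror image of $K$ follows from the theorem for $K$ by complex conjugation and $u\mapsto-\bar u$. So we may assume that $K$ has Conway notation $C(c_1,\dots,c_r)$ with $r\ge2$, $c_j\ge1$ and $c_1,c_r\ge2$. Since $C(2,c_2,2)$ has two components, we may also assume that $c_3\ge3$ if $r=3$. Number the crossings $1,\dots,c$ along the plat, and put $d:=c-3$. Let $\ep_i=1$ if crossing $i$ is in an odd-numbered twist region, and $\ep_i=-1$ otherwise. For $k=(k_2,\dots,k_{c-2})$ put $(Ek)_i:=\ep_i(k_i-k_{i-1})$ for $3\le i\le c-2$.

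\begin{prop}\label{prop:sum}
Let $f_i'(k):=1/\prod_{j=1}^k(1-q^{\ep_ij})$, with support $0\le k<2N$. There are factors $f_2,\dots,f_{c-2}$ with support $0\le k<N$ and $\sum\deg f_i=0$ such that
\begin{equation}\label{eq:sum}
 (1-x)J_N(K;q)=\sum_{k\in\Z^d}\prod_{i=2}^{c-2}f_i(k_i)\prod_{i=3}^{c-2}f_i'\bigl((Ek)_i\bigr).
\end{equation}
At $u=0$, the potential of $f_i$ is $\ep_i\bigl(\frac{\pi^2}6-\Li_2(z)\bigr)+\ep_{i+1}\bigl(\frac{\pi^2}6-\Li_2(1/z)\bigr)$ modulo $4\pi^2$.
\end{prop}
\begin{proof}
We use the Kauffman bracket with variable $-q^{-1/4}$. Put $\{k\}:=q^{k/2}-q^{-k/2}$, $[k]:=\{k\}/\{1\}$ and $\Delta:=(-1)^n[N]$. The skein space of a ball with four ends colored $n$ has as a basis the projectors onto the channels $2k$, $0\le k\le n$. We identify it with the space of functions of $k$. The identity tangle is the function $1$, and gluing two balls gives the form $\langle f,g\rangle=\sum[2k+1]f(k)g(k)$.

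A half twist acts by $q^{-(N^2-1)/4}\sT$, where $\sT$ is multiplication by $\lambda_k$. A quarter turn of the diagram acts by an involution $\sF$. The recoupling formula \cite{KR,MV} says that $\sF g(k)=\Delta^{-1}\sum_{k'}[2k'+1]F(k,k')g(k')$, with the $q$-Racah polynomial
\[
 F(k,k')={}_4\phi_3\bigl(q^{-k},q^{k+1},q^{-k'},q^{k'+1};q,qx,q/x;q,q\bigr).
\]
Thus, for an integer $e$ depending only on $K$,
\[
 \Delta J_N(K;q)=q^{e(N^2-1)/2}\langle1,\sT^{\pm c_r}\sF\cdots\sF\sT^{-c_2}\sF\sT^{c_1}1\rangle .
\]

Newton interpolation in the variable $y_k:=q^{k+1/2}+q^{-k-1/2}$ gives the dual bases
\[
 \pi_j(k):=\frac{\{k+j\}!}{\{k-j\}!\,\{j\}!^2},\qquad
 \varphi_j(k):=\frac{(-1)^{j-k}\{1\}\{j\}!^2}{\{j-k\}!\,\{j+k+1\}!}.
\]
Put $g_j:=(qx)_j(q/x)_j/(q)_j^2$, and let $\sD$ be multiplication by $D_k:=x^{-k}(qx)_k/(q/x)_k$. Term by term, $F=\sum_j\pi_j(k)\pi_j(k')/g_j$. Sears' transformation \cite{GR} gives
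\begin{align*}
 F(k,k')&=D_{k'}^{-1}\,{}_4\phi_3\bigl(q^{-k'},q^{k'+1},q^{k-n},q^{-n-k-1};q,q^{-n},q^{-n};q,q\bigr)\\
 &=\Delta D_kD_{k'}^{-1}\sum_j\varphi_{n-j}(k)\pi_j(k').
\end{align*}
Therefore
\begin{equation}\label{eq:F}
 \sF\pi_j=\Delta g_j\varphi_j,\qquad\sF\varphi_j=(\Delta g_j)^{-1}\pi_j,\qquad\sF\sD\varphi_j=\sD\varphi_{n-j}.
\end{equation}
For $m=0,\pm1$, Bailey's lemma \cite{And} with parameters $(a,\rho_1,\rho_2)=(q,\infty,qx^m)$ gives
\[
 \sT\sD^m\varphi_l=\sum_{j\le l}(-q^{1/2})^{l-j}B_m(l,j)\varphi_j,\qquad
 B_m(l,j):=\frac{(q)_l^2\,\lambda_jx^{-mj}(qx^m)_j}{(qx^{-m})_l\,(q)_{l-j}\,(q)_j^2}.
\]
On the basis $\pi$ the matrix is the transpose. The matrix of $\sT^{-1}\sD^m$ is obtained by inverting $q$.

Start from $1=\pi_0$ and expand after each crossing, calling the index $k_i$. If $r$ is even, use the bases $\pi$ and $\varphi$ in alternate twist regions. If $r$ is odd, write the passage from the second region to the third as $(\sT\sD)(\sD^{-1}\sF\sD)(\sD^{-1}\sT^{-1})$. Use the last formula of \eqref{eq:F} there, continue alternately, and from that place on let $k_i$ be $n$ minus the index.

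In both cases the last region uses $\varphi$, and $\langle1,\varphi_j\rangle=\delta_{j0}$. The first two and the last two crossings have $m=0$, so the identities $B_0(j,0)=1$ and $\sum_jB_0(l,j)=(q)_l$ eliminate $k_1$ and $k_{c-1}$. The terms $1/(q)_{l-j}$ give the $f_i'$, and we collect everything else in the $f_i$.

It remains to check the form of the $f_i$. We have
\[
 (qx)_j=(q)_{N+j}/(q)_N,\quad(q/x)_j=x^{-j}\lambda_j(q)_n/(q)_{n-j},\quad x^j=\lambda_{N+j}/(\lambda_N\lambda_j).
\]
So $(1-x)g_j$ is a factor of degree $-2$. The first formula of \eqref{eq:F} is used once more than the second, and each end of the plat has degree $1$. For odd $r$, the constants $(q)_N(q)_n$ and the degrees of the two modified crossings cancel. The powers of $-q^{1/2}$ cancel, except for $(-q^{1/2})^n$ when $r$ is odd. Since $J_N\in\Z[q^{\pm1}]$, we have $e\equiv r\pmod2$. The remaining monomial is thus an integer power of $q^{N^2-1}$, times $\lambda_N/\lambda_1$ if $r$ is odd, and this is a product of constants. The statement about potentials follows from \eqref{eq:pot}.
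\end{proof}

Let $V(\sigma,u):=\sum U_{f_i}(\sigma_i,u)+\sum U_{f_i'}((E\sigma)_i)$ be the total potential. Put $X_i:=e^{\sigma_i}$, $X_1:=\infty$, $X_{c-1}:=0$ and $Z_i:=X_i/X_{i-1}$. Then
\begin{equation}\label{eq:V}
 V(\sigma,0)\equiv\sum_{i=2}^{c-1}\ep_i\Bigl(\Li_2(Z_i)-\Li_2(X_i)-\Li_2(1/X_{i-1})+\frac{\pi^2}6\Bigr)\pmod{4\pi^2}.
\end{equation}
Its critical points satisfy $P_i^{\ep_i}=Q_i^{\ep_{i+1}}$ for $2\le i\le c-2$, where
\[
 P_i:=\frac{1-X_i}{1-Z_i},\qquad Q_i:=\frac{1-1/X_i}{1-Z_{i+1}}.
\]
At a critical point $\Im V$ equals
\[
 \mathcal V:=\sum_{i=2}^{c-1}\ep_i\bigl(D(Z_i)-D(X_i)+D(X_{i-1})\bigr).
\]
The next two propositions are proved in Appendices~\ref{sec:A} and \ref{sec:B}.

\begin{prop}\label{prop:positive}
The function $V(\sigma,0)$ has a critical point $\sigma^0$ with $\mathcal V=\Vol(K)$ whose imaginary part $\theta=\theta^0$ satisfies
\begin{equation}\label{eq:positive}
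 0<\theta_i<2\pi,\qquad0<(E\theta)_i<\pi,\qquad\ep_i(\theta_i-\pi)>0\ \text{ if }\ep_i\ne\ep_{i+1}.
\end{equation}
The loop around the first twist region has trace $1+X_2^0$ under $\rho_0$.
\end{prop}

\begin{prop}\label{prop:stable}
Consider a sequence of points with coordinates $X_i\in\C^\times$ $(2\le i\le c-2)$ and $Z_i\in\C^\times\setminus\{1\}$ $(3\le i\le c-2)$. Suppose that $Z_i\sim X_i/X_{i-1}$, and that for each $i$ either $X_i=1$ or $P_i^{\ep_i}\sim Q_i^{\ep_{i+1}}$. If $\liminf\mathcal V\ge\Vol(K)$, then $X\to X^0$.
\end{prop}

Let $H$ be the Hessian of $V$ in $\sigma$. At $u=0$ its imaginary part is the quadratic form
\begin{equation}\label{eq:convex}
 \sum_i\ep_i\Im\frac{Z_i}{1-Z_i}\,(y_i-y_{i-1})^2+\sum_i(\ep_{i+1}-\ep_i)\Im\frac{X_i}{1-X_i}\,y_i^2 .
\end{equation}
Since $r\ge2$, it is positive definite under \eqref{eq:positive}. So $\sigma^0$ extends to a holomorphic family of nondegenerate critical points $\sigma(u)$. We write $V(u):=V(\sigma(u),u)$.

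\section{Poisson summation formula}\label{sec:Poisson}
Fix $p$, and put $\tau=1/t$, $\tilde N=p$ and $w=N/t-p$. Then $h=\xi/N$, $x=e^u$, and $\tilde q=e^{-2\pi\i t}$ agrees with the notation of Theorem~\ref{thm:main}. Put
\[
 \tilde J:=(1-\tilde q^p)J_p(K;\tilde q),\qquad v_K:=\Vol(K)/2\pi .
\]
Since $\tilde J$ is a nonzero Laurent polynomial in $\tilde q$, there is $t_0\ge1$ such that $\log|\tilde J|=O(|\Im t|)=O(|ut|)$ for $|\Im t|\ge t_0$. Until the last paragraph of Section~\ref{sec:saddle} we assume that $|\Im t|\ge t_0$, that $|t|$ is large, and that $u$ is small.

For $\bl=(a,b)\in\Z^{d-1}\times\Z^d$ we define the shifted sum
\[
 \phi(\bl):=\sum_kq^{b\cdot k}\prod_if_i(k_i)\prod_if_i'\bigl((Ek)_i+a_i\bigr).
\]
Thus $\phi(0)=(1-x)J_N$, and $\phi(\bl)=0$ unless all $|a_i|\le3N$. Write $|\bl|$ for the $\ell^1$-norm. By Lemma~\ref{lem:size},
\begin{equation}\label{eq:apriori}
 |\phi(\bl)|\le e^{C_0|t|+|\bl|}.
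\end{equation}

Let $\mu$ run over the $2d-1$ factors in \eqref{eq:sum}. Multiplying the factor $\mu$ by $q^{\text{argument}}$, or increasing its argument by $1$, acts on $\phi$ by the operator $\sM_\mu$ or $\sS_\mu$, where
\begin{align*}
 \sM_\mu\phi&=\phi(a,b+e_i),&\sS_\mu\phi&=q^{-b_i}\phi(a-Ee_i,b)&&(\mu=f_i),\\
 \sM_\mu\phi&=q^{a_i}\phi(a,b+E^{\top}e_i),&\sS_\mu\phi&=\phi(a+e_i,b)&&(\mu=f_i').
\end{align*}
Operators with different $\mu$ commute. Write $R_\mu(qz,x)=\beta_\mu(z)/\alpha_\mu(z)$ with coprime Laurent polynomials. If $\mu=f_i$, multiply both by $(1-qz)(1-qz/x)$, which kills the boundary terms of the support. Then
\[
 \sL_\mu\phi=0,\qquad\sL_\mu:=\alpha_\mu(\sM_\mu)\sS_\mu-\beta_\mu(\sM_\mu),
\]
at all $\bl$ with $|a_i|<N-1$.

Suppose that $\bl/t\to\kappa=(\kappa^a,\kappa^b)$. Near $\bl$, the operator $\sL_\mu$ tends to an operator with constant coefficients. Its symbol $L_\mu(\bz)$ is a Laurent polynomial in $\bz=(\eta,X)$ depending on $(\kappa,u)$. At $u=0$, with $Z_i:=e^{2\pi\i\ep_i\kappa^a_i}X_i/X_{i-1}$, the equations $L_\mu(\bz)=0$ read
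\begin{equation}\label{eq:limit}
 \eta_i(1-Z_i)=1,\qquad\text{and}\qquad X_i=1\ \text{ or }\ e^{2\pi\i\kappa_i^b}P_i^{\ep_i}=Q_i^{\ep_{i+1}}.
\end{equation}
Each critical point of
\[
 V_\kappa(\sigma,u):=\sum U_{f_i}(\sigma_i,u)+\sum U_{f_i'}\bigl((E\sigma)_i+2\pi\i\kappa_i^a\bigr)+2\pi\i\,\kappa^b\cdot\sigma
\]
gives a common zero of the $L_\mu$. There $dL_\mu=\beta_\mu\,d\log(S_\mu/R_\mu)$, where $S_\mu$ is the symbol of $\sS_\mu$. Eliminating the $d\log\eta_i$ gives
\begin{equation}\label{eq:Jac}
 \det\bigl(\partial L_\mu/\partial\log\bz\bigr)=\pm\det H\prod_\mu\beta_\mu,
\end{equation}
where $H$ is the Hessian of $V_\kappa$ and the sign is fixed. We write $\bz(u)$ for the zero given by $\kappa=0$ and $\sigma(u)$.

We now let $\phi_{t+j}$ denote the function $\phi$ for the pair $(t+j,N+pj)$. This pair has the same $\tilde q$, and its parameter $u$ is multiplied by $t/(t+j)$.

\begin{lem}\label{lem:recursion}
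There is an entire function $\mathcal K$ on $\C^{2d-1}$, holomorphic in $(1/t,u)$ near $(0,0)$, such that
\[
 \phi_{t+1}(a',b')=\sum_{a,b}\mathcal K\Bigl(a-a'+\frac at,\ b-b'+\frac{b'}{t+1}\Bigr)\phi_t(a,b).
\]
On sets with bounded imaginary part, $\mathcal K$ decays uniformly faster than any exponential. Put $\Lambda(\bz):=\sum_\bl\mathcal K(\kappa+\bl)\bz^\bl$ at $1/t=0$. If $u=0$, $\kappa$ is real, and \eqref{eq:limit} holds, then
\begin{equation}\label{eq:Lambda}
 \log|\Lambda(\bz)|=\mathcal V/2\pi-\kappa\cdot\log|\bz| .
\end{equation}
\end{lem}
\begin{proof}
Put $\tau_1:=1+1/t$. Then $e^{2\pi\i\tau_1}=e^{2\pi\i/t}$, $e^{-2\pi\i/\tau_1}=e^{2\pi\i/(t+1)}$ and $N\tau_1-(N+p)=w$. Apply Lemma~\ref{lem:kernel}~(i), with $\tau_1$ in place of $\tau$, to every factor of $\phi_{t+1}$. Call its summation index $m$, and put $s=k\tau_1-m$. The phase $e^{2\pi\i b'\cdot m/(t+1)}$ equals $e^{2\pi\i b'\cdot s/\tau_1}$. Poisson summation over $m\in\Z^d$ then gives the formula, with
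\[
 \mathcal K(\alpha,\beta):=\int_{\R^d}e^{-2\pi\i\beta\cdot s}\prod\Xi_{f_i}(s_i)\prod\Xi_{f_i'}\bigl((Es)_i+\alpha_i\bigr)\,ds .
\]
The decay in $\alpha$ comes from that of the $\Xi_\mu$, and the decay in $\beta$ from shifting the contour.

Write $X=e^{2\pi\i s}$. Poisson summation over $b$ gives
\[
 \Lambda(\bz)=e^{-2\pi\i\kappa^b\cdot s}\prod_\mu\sum_{j\in\Z}\Xi_\mu(s_\mu+j)S_\mu^{\,j},
\]
where $s_\mu$ is $s_i$ or $(Es)_i+\kappa_i^a$. Lemma~\ref{lem:kernel}~(ii) applies to each sum. Finally $\sum\nu_\mu D(e^{2\pi\i s_\mu})=\mathcal V$ and $\prod|S_\mu|^{-\Re s_\mu}=|\eta|^{-\kappa^a}$.
\end{proof}

\begin{prop}\label{prop:ratio}
Suppose that for some constant $C$
\begin{equation}\label{eq:lower}
 \max_{|\bl|\le C}|\phi(\bl)|\ge e^{(v_K-o(1))|t|}\qquad\text{as }t\to\infty\text{ and }u\to0 .
\end{equation}
Then there is $\varepsilon>0$ such that for each $\bl$ we have $\phi(\bl)/\phi(0)-\bz(u)^\bl\to0$ as $t\to\infty$, uniformly for $|u|\le\varepsilon$.
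\end{prop}
\begin{proof}
\emph{Step 1: a spectral gap.}
Take a small neighborhood $\mathcal U$ of $\bz(0)$ in which, for $\kappa=0$ and small $u$, the only common zero of the $L_\mu$ is $\bz(u)$. By Proposition~\ref{prop:stable} there is $\delta\in(0,v_K)$ such that every solution of \eqref{eq:limit} with $|\kappa|\le\delta$ and $\mathcal V/2\pi\ge v_K-2\delta$ lies in $\mathcal U$.

For large $\varrho\ge4C_0+1$, consider the compact set of pairs $(\kappa,\bz)$ with $\kappa$ real and
\begin{equation}\label{eq:spec}
 |\kappa|\le1,\qquad\bigl|\log|z_j|\bigr|\le\varrho\ \text{ for all }j,\qquad\kappa\cdot\log|\bz|=\varrho|\kappa| .
\end{equation}
On this set $\bz\in\mathcal U$ forces $\kappa=0$. Since $\mathcal V$ is bounded and $\varrho$ is large, \eqref{eq:Lambda} shows that every solution of \eqref{eq:limit} in this set with $\bz\notin\mathcal U$ has $\log|\Lambda|\le v_K-2\delta$.

By compactness there is $\varepsilon_0>0$ such that the following holds for $|u|\le\varepsilon_0$, with $L_\mu$ and $\Lambda$ taken at the parameter $\kappa(p+w)/|p+w|$. Every common zero satisfying \eqref{eq:spec} has $\log|\Lambda|<v_K-\delta$, except for $(0,\bz(u))$, where $\log|\Lambda|>v_K-\delta$.

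\emph{Step 2: records.}
Put $\|\phi\|:=\max_\bl|\phi(\bl)|e^{-\varrho|\bl|}$. Call $(t,N)$ a \emph{record of length $J$} if $\|\phi_t\|\ge1$ and $\|\phi_{t-j}\|\le e^{-j(v_K-\delta)}\|\phi_t\|$ for $0\le j\le J$. Consider a sequence of records with $t,J\to\infty$ whose parameters converge to some $u$ with $|u|\le\varepsilon_0$. We claim that
\begin{equation}\label{eq:claim}
 \phi_t(\bl)/\phi_t(0)\to\bz(u)^\bl,\qquad\text{and eventually}\quad\|\phi_{t+1}\|>e^{v_K-\delta}\|\phi_t\|.
\end{equation}
It suffices to prove this along a subsequence.

Let $\bl_t$ attain $\|\phi_t\|$. By \eqref{eq:apriori}, $|\bl_t|\le|t|/4$. We may assume that $\bl_t/|t|\to\kappa$ and that the limits
\[
 \psi_j(\bl):=\lim\phi_{t-j}(\bl_t+\bl)/\phi_t(\bl_t)\qquad(j\ge0)
\]
exist. Then $\psi_0(0)=1$ and $|\psi_j(\bl)|\le e^{-j(v_K-\delta)}W(\bl)$, where
\[
 W(\bl):=\prod_{\kappa_i\ne0}e^{\varrho\operatorname{sgn}(\kappa_i)l_i}\prod_{\kappa_i=0}e^{\varrho|l_i|}.
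\]
So $\bz^\bl\mapsto\psi_j(\bl)$ is a functional on the Banach algebra $\ell^1(W)$ of Laurent series. The spectrum of this algebra is the set of $\bz$ satisfying \eqref{eq:spec}. The $\psi_j$ kill the closed ideal generated by the $L_\mu$. By Lemma~\ref{lem:recursion} and dominated convergence, $\psi_0(g)=\psi_j(\Lambda^jg)$.

Suppose that functionals with these properties, and with norms $O(e^{-j(v_K-\delta)})$, kill a closed ideal which contains the $L_\mu$ and whose zero set misses $\bz(u)$. By Step~1 the spectral radius of $\Lambda$ in the quotient is less than $e^{v_K-\delta}$, so $\psi_0=0$. This proves first that $\kappa=0$.

Next write $L_\mu=\sum_iG_{\mu i}\cdot(z_i-z_i(u))$ with Laurent polynomials $G_{\mu i}$. By Cramer's rule, the functionals $g\mapsto\psi_j((z_i-z_i(u))g)$ also kill the multiples of $\det G$. By \eqref{eq:Jac}, $\det G$ does not vanish at $\bz(u)$. So the same argument gives $\psi_0(\bl)=\bz(u)^\bl$. Since $|\log|z_i(u)||<\varrho$, the maximality of $\bl_t$ forces $\bl_t=0$ eventually. Lemma~\ref{lem:recursion} now gives $\phi_{t+1}(0)/\phi_t(0)\to\Lambda(\bz(u))$, and \eqref{eq:claim} follows.

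\emph{Step 3: every large $t$ is a record.}
Choose a small $\varsigma>0$ with $3C_0\varsigma<\delta/2$, and let $\varepsilon$ be much smaller than $\varsigma\varepsilon_0$. For $|u|\le\varepsilon$ and $0\le j\le(1-\varsigma)\Re t$, the parameter of $\phi_{t-j}$ has modulus at most $\varepsilon_0$. Put $A_j:=e^{j(v_K-\delta)}\|\phi_{t-j}\|$ in this range. If $\varepsilon$ is small and $t$ is large, then $A_0\ge e^{(v_K-\delta/2)|t|}$ by \eqref{eq:lower}. By \eqref{eq:apriori}, $A_j<A_0$ for $j\ge(1-2\varsigma)\Re t$.

So if $j^*$ maximizes $A_j$, then $t-j^*$ is a record of length at least $\varsigma\Re t-1$. If $j^*>0$, then \eqref{eq:claim} gives $A_{j^*-1}>A_{j^*}$ for large $t$, which is impossible. Hence $j^*=0$, and \eqref{eq:claim} applies to $t$ itself.
\end{proof}

\section{Saddle point method}\label{sec:saddle}
Let $\mathcal F_\bl(\sigma):=e^{b\cdot\sigma}\prod\hat f_i(s_i)\prod\hat f_i'((Es)_i+a_i\tau)$ be the interpolated summand of $\phi(\bl)$. Its potential is $V_{\bl/t}$. The contribution expected from a critical point $\sigma$ with $\Im H>0$ is
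\[
 I(\bl):=(\i/h)^d(2\pi)^{d/2}\det(H/h)^{-1/2}\mathcal F_\bl(\sigma).
\]
We will prove $\phi(0)\sim\tilde JI(0)$. We begin with the analogous statement at a point where it is easy.

Put $\theta_i^*:=\pi+(\ep_i-\ep_{i+1})\pi/3$, and define $\kappa^{*a}$ by $(E\theta^*)_i+2\pi\kappa_i^{*a}=\pi/3$. Then $|\kappa_i^{*a}|\le1/2$. At $\sigma=\i\theta^*$ and $u=0$ all the $R_\mu$ have modulus one. Hence there is a real $\kappa^{*b}$ for which $\i\theta^*$ is a critical point of $V_{\kappa^*}$. Along the segment from $(0,\theta^0)$ to $(\kappa^*,\theta^*)$, the inequalities \eqref{eq:positive} hold with $E\theta+2\pi\kappa^a$ in place of $E\theta$. So \eqref{eq:convex} is positive definite there. For $\bl$ within bounded distance of $0$ or of $|t|\kappa^*$, we define $I(\bl)$ using the critical point near $\sigma^0$ or near $\i\theta^*$.

\begin{lem}\label{lem:regular}
If $\bl=|t|\kappa^*+O(1)$, then $\phi(\bl)\sim\tilde JI(\bl)$, uniformly for small $u$.
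\end{lem}
\begin{proof}
On the unit circle $\pm D$ has its only maximum at $e^{\pm\pi\i/3}$. By Lemma~\ref{lem:size}, as $u\to0$ the summand has maximal exponential size exactly where $k/|t|\in\theta^*/2\pi+\Z^d$. Fix small cubes around these points. If $u$ is small enough, the terms outside them are $O(e^{-\delta'|t|}|I(\bl)|)$ for some $\delta'>0$ independent of $u$.

On the cube around $\theta^*/2\pi+m$, Lemma~\ref{lem:factor}~(i) writes the summand as $\mathcal F_\bl(2\pi\i(k\tau-m))$ times the $m$-th term of \eqref{eq:sum} for $(\tilde q,p)$. We apply Poisson summation with a smooth cutoff to the first of these, as in \cite[\S4]{Oh1} and \cite[Appendix~A]{Mu3}. The gradient of the potential is small on the cube. So a small imaginary displacement of the center of the cube makes the nonzero Fourier modes exponentially smaller than $I(\bl)$. By Cauchy's theorem the zero mode is, up to an exponentially small error, an integral through the critical point that does not depend on $m$. This integral is asymptotic to $I(\bl)$.

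Summing over $m$ gives $\tilde J$. The errors remain negligible, because $1/\tilde J$ and the finitely many terms of $\tilde J$ are bounded by $e^{O(|ut|)}$.
\end{proof}

\begin{prop}\label{prop:asy}
We have $\phi(0)\sim\tilde JI(0)$ and $\phi(\bl)/\phi(0)-\bz(u)^\bl\to0$, uniformly for small $u$.
\end{prop}
\begin{proof}
\emph{Step 1: a solution of the transposed equations.}
Let $\bl$ be within bounded distance of the segment $[0,|t|\kappa^*]$. Let $\theta(\bl)$ be an affine function, with gradient $O(1/|t|)$, which equals $\theta^0$ and $\theta^*$ at the two ends. Put
\[
 \psi(\bl):=\int_{[-M,M]^d+\i\theta(\bl)}\frac{d\sigma}{\mathcal F_\bl(\sigma)\prod_\mu\beta_\mu},
\]
where $\beta_\mu$ is evaluated at $e^{2\pi\i s_\mu}$ and $s_\mu$ is the argument of the factor $\mu$.

For a single factor $f$, the function $G:=1/(\beta\hat f)$ satisfies $(\alpha G)(s-\tau)=(\beta G)(s)$. The transposes of $\sM_\mu$ and $\sS_\mu$ act on the corresponding $G$ by multiplication by $z$ and by $s\mapsto s-\tau$, up to a translation of the contour by $O(1/|t|)$. So, by Cauchy's theorem, $\sL_\mu^{\top}\psi$ consists only of contributions from the boundary of the cube.

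We have $\Im\Li_2(e^{y+\i\theta})=(\pi-\theta)\max(y,0)+O(1)$ for $0<\theta<2\pi$. Hence $\Im V_\kappa(y+\i\theta,0)$ differs by a bounded amount from a positively homogeneous function of $y$ which is affine in $(\kappa,\theta)$. At both ends of the segment, $\Im V_\kappa$ is strictly convex in $y$ and has a critical point, so this function is positive for $y\ne0$. It is therefore positive along the whole segment. Given $C_1$, we can thus choose $M$, and then restrict $u$, so that
\begin{equation}\label{eq:error}
 \sL_\mu^{\top}\psi=O(e^{-C_1|t|}).
\end{equation}
Near the two ends the same convexity allows us to use the saddle point method, which gives
\begin{equation}\label{eq:psi}
 \psi(\bl)\sim\frac{(2\pi)^{d/2}\det(H/h)^{-1/2}}{\mathcal F_\bl\prod\beta_\mu}=\frac{(2\pi\i)^d}{I(\bl)\det H\prod\beta_\mu}.
\end{equation}

\emph{Step 2: the Wronskian.}
Write $\sL_\mu=\sum_v\sL_{\mu,v}$, where $\sL_{\mu,v}$ is the shift by $v\in\Z^{2d-1}$ times a function. For a family $\bv=(v_\mu)$, let $[\bl;\bv]$ be the oriented parallelepiped $\bl+\sum[0,1]v_\mu$ in $\R^{2d-1}$. Near the segment consider the chain
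\[
 \mathcal W:=\sum_{\bl,\bv}\psi(\bl)\,\Bigl(\prod_\mu\sL_{\mu,v_\mu}\phi\Bigr)(\bl)\,[\bl;\bv].
\]
Fix $\mu$ and the $v_{\mu'}$ with $\mu'\ne\mu$, and put $\phi':=\prod_{\mu'\ne\mu}\sL_{\mu',v_{\mu'}}\phi$. The coefficient in $\partial\mathcal W$ of the face at $\bl$ spanned by these $v_{\mu'}$ is
\[
 \pm\bigl((\sL_\mu^{\top}\psi)\phi'-\psi\,\sL_\mu\phi'\bigr)(\bl).
\]
The second term vanishes because operators with different indices commute. The first is $O(e^{-2|t|})$ by \eqref{eq:apriori} and \eqref{eq:error}, if $C_1$ is large. A generic path along the segment crosses $O(|t|)$ faces. So the multiplicities of $\mathcal W$ at generic points near the two ends differ by $O(e^{-|t|})=o(\tilde J)$.

\emph{Step 3: evaluation.}
Let $\bl$ be near one of the ends, and let $\bz$ be the common zero given by the critical point there. We have $I(\bl+\bl')\sim I(\bl)\bz^{\bl'}$, so $\psi(\bl+\bl')\sim\psi(\bl)\bz^{-\bl'}$. Suppose also that $\phi(\bl+\bl')\sim\phi(\bl)\bz^{\bl'}$. The lattice translates of $[0;\bv]$ cover a generic point with total multiplicity $\det\bv$. By multilinearity of the determinant, \eqref{eq:Jac} and \eqref{eq:psi}, the multiplicity of $\mathcal W$ is asymptotic to
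\begin{equation}\label{eq:Wronskian}
 \psi(\bl)\phi(\bl)\det\bigl(\partial L_\mu/\partial\log\bz\bigr)\sim\pm(2\pi\i)^d\phi(\bl)/I(\bl).
\end{equation}

Near $|t|\kappa^*$ this applies by Lemma~\ref{lem:regular}. So the multiplicity is asymptotic to $\pm(2\pi\i)^d\tilde J$ at both ends. Near $0$ it is a sum of boundedly many products $\psi(\bl)\phi(\bl')$ with bounded coefficients, and $|\psi(\bl)|=e^{-(v_K+o(1))|t|}$ as $u\to0$ and $t\to\infty$. This proves \eqref{eq:lower}. By Proposition~\ref{prop:ratio}, \eqref{eq:Wronskian} now applies at $\bl=0$ too, and the proposition follows.
\end{proof}

Adding all the critical point equations gives $\prod R_{f_i}=1$. Also $\sum\deg f_i=0$ and $\deg f_i'=-1$. By Lemma~\ref{lem:factor}~(iii), Proposition~\ref{prop:asy} therefore says that
\begin{equation}\label{eq:main}
 (1-x)J_N(K;q)\sim\tilde J\,h^{-1/2}A(u)e^{V(u)/h},\qquad A(u)^2=\frac{\pm2\pi x^e}{\det H\prod_i(1-Z_i)},
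\end{equation}
for some integer $e$. The holomorphic functions $A$ and $V$ do not depend on $p$.

Finally we remove the condition $|\Im t|\ge t_0$. For fixed $N$ the function
\[
 \mathcal E(t):=(1-x)J_N(K;q)\,h^{1/2}A(u)^{-1}e^{-V(u)/h}-\tilde J
\]
is holomorphic for $|u|\le\varepsilon$. For any fixed $t_1\ge t_0$ it tends to $0$ uniformly on $|\Im t|=t_1$. Between these lines it is bounded by $e^{O(N)}$, since $\log|q|=O(N^{-2})$ there and $J_N$ has degree $O(N^2)$ and coefficients bounded by $e^{O(N)}$ \cite{GL}. For $t'$ in the strip, apply the maximum principle to $\mathcal E(t)e^{-(t-t')^2}$. We obtain
\begin{equation}\label{eq:strip}
 \mathcal E(t)\to0\quad\text{uniformly for }|\Im t|\le t_1\text{ and }|u|\le\varepsilon/2 .
\end{equation}

\section{Chern--Simons invariant and Reidemeister torsion}\label{sec:CS}
Note that $\Im t=2\pi N\Re u/|\xi|^2$ and $\tilde q^p=e^{2\pi\i u/h}$. So Theorem~\ref{thm:main} follows from \eqref{eq:main} and \eqref{eq:strip} once we show that
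\[
 V(u)+2\pi\i u=S_u,\qquad A(u)^2/x=\pm\pi T_u .
\]

\begin{lem}\label{lem:character}
Let $p=1$, and let $u$ be small with $\Re u\ne0$. Adding a knot $\gamma\subset S^3\setminus K$ with the two-dimensional color multiplies the bracket of $K$ by a factor tending to $-\tr\rho_u(\gamma)$. Here $\rho_u$ is lifted to $\mathrm{SL}(2;\C)$ so that the meridian has eigenvalue $e^{\xi/2}$.
\end{lem}
\begin{proof}
The loop around the first twist region acts by $-\sy$, where $\sy$ is multiplication by $y_k$. We have
\begin{equation}\label{eq:y}
 \sy\pi_j=y_j\pi_j+\{j+1\}^2\pi_{j+1}.
\end{equation}
It follows by induction that $\sy^m$ multiplies the $j$-th coefficient of $\sT^21=\sum(-q^{1/2})^j(q)_j\pi_j$ by a Laurent polynomial in $q^{1/2}$ and $X=q^j$, whose value at $q^{1/2}=1$ is $(1+X)^m$. By Proposition~\ref{prop:asy}, inserting $\sy^m$ multiplies $J_N$ by a factor tending to $(1+X_2(u))^m$. A meridian multiplies it by $-2\cosh(\xi/2)$.

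The skein module of $S^3\setminus K$ is a quotient of that of the exterior of the first trivial tangle, which is a thickened pair of pants. It is therefore spanned by monomials in these two curves. So the limit exists for every link, and it is an algebra homomorphism on the skein algebra at bracket variable $-1$. By \cite{Bul} it is given by a character. This character depends holomorphically on $u$, and at $u=0$ it is that of $\rho_0$ by Proposition~\ref{prop:positive}. Hence it is the character of $\rho_u$.
\end{proof}

\begin{lem}\label{lem:S}
We have $V(u)+2\pi\i u=S_u$, and $A(u)e^{-u/2}$ is even.
\end{lem}
\begin{proof}
The right-hand side of \eqref{eq:V} is Yokota's potential function for the standard open diagram of $K$; see \cite{OT} and \cite[\S2.2]{GY}. Its value at the geometric critical point is $\cv(K)$ modulo $\pi^2$ \cite{Yok}. We choose the representative $\cv(K):=V(0)$.

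Adding the longitude to $K$ replaces the color $N$ by the sum of the colors $N+1$ and $N-1$. At fixed $q$ these colors correspond to $u+h$ and $u-h$. Since \eqref{eq:main} is uniform in $u$, Lemma~\ref{lem:character} shows that the longitude has trace $2\cosh V'(u)$. Changing the framing by one shows in the same way that the product of the longitude and the meridian has trace $2\cosh(V'(u)+\xi/2)$.

Hence $V'(u)=v(u)/2+j\pi\i$ for an odd integer $j$, with the orientation of the longitude prescribed by the skein relation. Whether this orientation has $\Im v'(0)>0$ is a comparison of orientation conventions for $S^3$, and does not depend on $K$. It does for the figure-eight knot, where $V''(0)=\sqrt{-3}$.

To find $j$, let $p'$ be a prime and let $t=m/p'$ with $m$ a large integer not divisible by $p'$. By Habiro's cyclotomic expansion \cite{Hab}, $J_N(K;q)=J_{N'}(K;q)$ whenever $q^{N+N'}=1$. So $J_N(K;q)=J_{m-N}(K;q)$ and $J_{p'-1}(K;\tilde q)=1$. Apply \eqref{eq:strip} to the color $N$ with $p=1$, and to the color $m-N$ with $p=p'-1$. Their parameters are $u$ and $-u$, and $V(u)-V(-u)=2j\pi\i u$. Comparing the two results gives
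\[
 \tilde q^{\,j+1}e^{-u}A(u)/A(-u)\to1
\]
for small imaginary $u$. Here $\tilde q$ is a primitive $p'$-th root of unity. Letting $u\to0$ shows that every prime divides $j+1$. So $j=-1$, and both statements follow.
\end{proof}

\begin{lem}
We have $A(u)^2/x=\pm\pi T_u$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the four-holed bridge sphere. Let $\mathcal X$ be the surface of characters of $\Sigma$ with the same boundary traces as $\rho_u$, and $\omega$ its Goldman symplectic form. The two trivial tangles define two lines in $\mathcal X$ that meet at $\rho_u$. Each line is the locus where the boundary of the separating disk of the tangle has trace $2$. The traces $y$ and $y'$ of the loops around the first and last twist regions are coordinates on these lines. We compare both sides of the lemma with $\omega_u:=\omega(\partial_y,\partial_{y'})$, which is an even function of $u$.

By \eqref{eq:y} and \eqref{eq:F}, the operators $\sy$ and $\sF\sy\sF$ are bidiagonal in each of the bases $\pi$, $\varphi$ and $\sD\varphi$. Their entries are Laurent polynomials in $q^{1/2}$, $x$ and $q^j$. Their $q$-commutator gives the third generator of the skein algebra of $\Sigma$. So this algebra acts by difference operators in each variable $k_i$.

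The symbols at $q=1$ define a map to $\mathcal X$ from the plane whose coordinates are $\sigma_i$ and the logarithm of the shift. Commutators tend to the Goldman bracket \cite{BFK}, so this map is symplectic for a normalization of $\omega$ independent of $K$. Divide the intertwining relation of a crossing by its matrix entry and let $q\to1$. This shows that consecutive maps agree on the correspondence generated by the potential of that crossing. In the same way, the potentials of the two ends of the plat generate the two lines, with $y=1+X_2$ and $y'=1+x^{e'}/X_{c-2}$ for some $e'\in\{0,1\}$.

Now solve the first $d-1$ critical point equations in terms of $\sigma_2$. This parametrizes the first line, and the last equation $\partial V/\partial\sigma_{c-2}=0$ defines the second. The matrix $H$ is tridiagonal with off-diagonal entries $\pm Z_i/(1-Z_i)$, so
\[
 \det H=\pm\prod_{i=3}^{c-2}\frac{Z_i}{1-Z_i}\cdot\frac d{d\sigma_2}\frac{\partial V}{\partial\sigma_{c-2}}
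 =\pm\prod_{i=3}^{c-2}\frac{Z_i}{1-Z_i}\cdot\frac{dy}{d\sigma_2}\frac{dy'}{d\sigma_{c-2}}\,\omega_u .
\]
Since $\prod Z_i=X_{c-2}/X_2$, we get $\det H\prod(1-Z_i)=\pm x^{e'}\omega_u$. By \eqref{eq:main} and the evenness in Lemma~\ref{lem:S}, $A^2/x=\pm2\pi/\omega_u$.

We turn to the torsion. Heusener and Porti \cite{HP} proved that the torsion volume form on the irreducible characters of a bordered surface is a constant times the product of the symplectic volume form and the differentials of the boundary traces. We apply this to $\Sigma$ and to the two pairs of pants. In bases of unit volume, $T_u$ is then the torsion of the Mayer--Vietoris sequence of the bridge decomposition.

This sequence has the subcomplex $\C\partial_y\oplus\C\partial_{y'}\to T_{\rho_u}\mathcal X$, with determinant $\omega_u$. The quotient is a complex $\C\to\C^4\to\C^4\to\C$ built from the variations of the meridians and the connecting map of the boundary torus. It depends on $u$ but not on $K$. Thus $T_u=\pm c(u)/\omega_u$ with $c(u)$ independent of $K$. For the figure-eight knot the critical point equation is $X_2+X_2^{-1}=2\cosh u-1$, and $\omega_u=\pm H=\pm(X_2-X_2^{-1})$. So $c(u)=\pm2$.
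\end{proof}

This finishes the proof of Theorem~\ref{thm:main}.

\appendix
\section{Proof of Proposition~\ref{prop:positive}}\label{sec:A}
Put $Q_1=P_{c-1}:=1$. When $Z_i=X_i/X_{i-1}$, a direct calculation and the five-term relation give
\begin{gather}
 X_i=\frac{1-P_i}{Q_{i-1}}=\frac{P_{i+1}}{1-Q_i},\label{eq:PQ}\\
 D(Z_i)-D(X_i)+D(X_{i-1})=D(P_i)+D(Q_{i-1}).\label{eq:five}
\end{gather}
So at a critical point the numbers $Y_i:=P_i^{\ep_i}=Q_i^{\ep_{i+1}}$ satisfy $\mathcal V=2\sum D(Y_i)$ and
\begin{equation}\label{eq:Y}
 Y_{i-1}^{\ep_i}Y_{i+1}^{\ep_{i+1}}=(1-Y_i^{\ep_i})(1-Y_i^{\ep_{i+1}}),\qquad Y_1=Y_{c-1}=1 .
\end{equation}
These are the gluing equations of the Sakuma--Weeks triangulation \cite{SW}, with two tetrahedra of shape $Y_i$ for each $2\le i\le c-2$. The following results hold for the two-bridge link $L$ defined by any non-constant sequence $\ep_2,\dots,\ep_{c-1}$.

\begin{thm}\label{thm:SW}
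\begin{enumerate}
\item \textup{(Volume rigidity \cite{Fra}.)} A solution of \eqref{eq:Y} with $Y_i\ne0,1$ for $2\le i\le c-2$ has $2\sum D(Y_i)\le\Vol(L)$. Equality holds only for the complete structure.
\item \textup{(Gu\'eritaud--Futer \cite{GF}.)} The complete structure has $\Im Y_i>0$. The arguments $\alpha_i,\beta_i,\gamma_i$ of $Y_i$, $1/(1-Y_i)$ and $1-1/Y_i$ have the form
\begin{gather*}
 \alpha_i=\pi-\vartheta_i,\qquad\beta_i+\gamma_i=\vartheta_i,\qquad\vartheta_1=\vartheta_{c-1}=\pi,\\
 \beta_i-\gamma_i=\ep_i\vartheta_{i-1}+\ep_{i+1}\vartheta_{i+1}-\tfrac12(\ep_i+\ep_{i+1})\vartheta_i .
\end{gather*}
Among all nonnegative angles of this form, they are the unique maximizer of the total volume.
\end{enumerate}
\end{thm}

Take the complete structure of $K$, and define $X_i^0$ by \eqref{eq:PQ}. We describe it by a Markoff map \cite{Bow,ASWY}. The crossings correspond to a strip of $c$ Farey triangles. Triangles $i$ and $i+1$ share an edge $e_i$, with left vertex $L_i$ and right vertex $R_i$. The edges $e_{i-1}$ and $e_i$ have the same left vertex if $\ep_i=1$, and the same right vertex otherwise.

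Label the two extreme vertices of the strip by $0$. Label the others by nonzero complex numbers, with chosen real arguments, so that
\[
 R_i^2/L_i^2=-Y_i,\qquad\arg L_i-\arg R_i=\vartheta_i/2\in(0,\pi/2].
\]
The arguments of adjacent vertices then differ by at most $\pi/2$. Let $z_i'$ and $z_i$ be the vertices opposite to $e_i$ in triangles $i$ and $i+1$. By \eqref{eq:Y} and Theorem~\ref{thm:SW}~(ii), $z_iz_i'=L_i^2+R_i^2$, and for $2\le i\le c-2$
\begin{equation}\label{eq:args}
 X_i^0=-z_i/z_i',\qquad\arg z_i+\arg z_i'=2\arg L_i-\beta_i=2\arg R_i+\gamma_i .
\end{equation}
The number $(z_i+z_i')/(L_iR_i)$ is a symmetric function of the vertices of either adjacent triangle with nonzero labels, so it does not depend on $i$. We scale all labels to make it $1$. Then the loop whose slope has label $m$ has trace $2-m^2$ under $\rho_0$ \cite{ASWY}. The loop around the first twist region has label $L_1$, and $L_1^2=Y_2=1-X_2^0$. This proves the last statement of the proposition.

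Choose $\arg(z_i+z_i')$ between the arguments of the nonzero terms, which differ by less than $\pi$. It is within $\pi/2$ of both $\arg L_i$ and $\arg R_i$. So $\arg(z_i+z_i')-\arg L_i-\arg R_i\in2\pi\Z$ changes by at most $\pi$ from one edge to the next, and is therefore constant. After shifting all arguments we have
\begin{equation}\label{eq:between}
 \arg L_i+\arg R_i=\arg(z_i+z_i').
\end{equation}

We claim that $\arg R_i<0<\arg L_i$ for all $i$. Let $R$ be a right vertex of maximal argument, and suppose that $\arg R\ge0$. Among the edges $e_i$ containing $R$, take the first for which $\arg L_i$ is maximal. Both $z_i'$ and $z_i$ are neighbors of $R$. So $\arg z_i'<\arg L_i$ and $\arg z_i\le\arg L_i$ whenever these labels are nonzero. This contradicts \eqref{eq:between} unless $i=1$ and $\arg z_1=\arg L_1$. In that case $\vartheta_2=\pi$, which is also impossible. The argument for left vertices is symmetric.

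All arguments therefore lie in $(-\pi/2,\pi/2)$, and $\theta_i^0:=\pi+\arg z_i-\arg z_i'$ lies in $(0,2\pi)$. If $\ep_i\ne\ep_{i+1}$, then $z_i$ and $z_i'$ are on opposite sides, with $z_i'$ on the right if $\ep_i=1$. This gives the third inequality of \eqref{eq:positive}. If $\ep_i=1$, then by \eqref{eq:args}
\[
 \theta_i^0-\theta_{i-1}^0=(\arg z_{i-1}'-\arg R_{i-1})+(\arg z_i-\arg R_i)=\gamma_{i-1}+\gamma_i>0 .
\]
Each bracket is at most $\pi/2$, with equality only across $e_1$ or $e_{c-1}$. The case $\ep_i=-1$ is symmetric. Both brackets are extremal only for the link $C(2,1,2)$, so \eqref{eq:positive} holds.

Finally, $\partial V/\partial\sigma_i$ is the difference of
\[
 \ep_i\bigl(\log(1-X_i)-\log(1-Z_i)\bigr)\quad\text{and}\quad\ep_{i+1}\bigl(\log(1-1/X_i)-\log(1-Z_{i+1})\bigr).
\]
Both are logarithms of $Y_i$, and by \eqref{eq:positive} both have imaginary part in $(-\pi,2\pi)$. Since $\Im Y_i>0$ they are equal. So $\sigma^0$ is a critical point.\qed

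\section{Proof of Proposition~\ref{prop:stable}}\label{sec:B}
It suffices to find a subsequence that converges to $X^0$. After multiplying the $X_i$ by factors tending to $1$, we may assume that $Z_i=X_i/X_{i-1}$ and $X_i\ne1$. We may also assume that all $X_i$, $P_i$ and $Q_i$ converge in $\C\cup\{\infty\}$. The relation $P_i^{\ep_i}\sim Q_i^{\ep_{i+1}}$ still holds whenever $X_i\not\to1$.

Suppose that $X_i\to1$. Then the terms $i$ and $i+1$ of $\mathcal V$ tend to $0$. Moreover $P_{i+1}\to1$ unless $X_{i+1}\to1$, and $Q_{i-1}\to1$ unless $X_{i-1}\to1$. Put $Y_i:=1$ if $X_i\to1$ or $i\in\{1,c-1\}$, and $Y_i:=P_i^{\ep_i}$ otherwise. By \eqref{eq:five}, $\mathcal V=2\sum D(Y_i)+o(1)$. By \eqref{eq:PQ}, the recursion \eqref{eq:Y} holds up to a factor $1+o(1)$ at every $i$ with $Y_i\not\to1$.

Consider a maximal interval $i_0<i<i_1$ of indices with $Y_i\not\to1$. We claim that if one of these $Y_i$ has a limit in $\C^\times$, then all do. Otherwise there is such an $i$ with a neighbor tending to $0$ or $\infty$. By \eqref{eq:Y}, one of $Y_{i-1}^{\ep_i}$ and $Y_{i+1}^{\ep_{i+1}}$ tends to $\infty$, say the second. Now \eqref{eq:Y} shows by induction that
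\[
 |Y_j^{\ep_j}|\big/\max\bigl(1,|Y_{j-1}^{\ep_j}|\bigr)\to\infty\qquad(i<j\le i_1).
\]
This contradicts $Y_{i_1}\to1$.

So each interval either contributes nothing to $\lim\mathcal V$, or converges to an exact solution of \eqref{eq:Y} for the signs $\ep_{i_0+1},\dots,\ep_{i_1}$. If these signs all equal $\ep$, the solution is $Y_{i_0+j-1}^{\ep}=(\sin j\zeta/\sin\zeta)^2$. The condition $Y_{i_1}=1$ forces $\zeta$ to be real, and the contribution is again zero. Otherwise, by Theorem~\ref{thm:SW}~(i), the contribution is at most the volume of the link defined by these signs.

On each interval of the last kind, take the numbers $\vartheta_i$ of the complete structure of that link. Put $\vartheta_i:=\pi$ for all other $i$. At an index with $\vartheta_i=\pi$ the three angles are nonnegative, because $0\le\vartheta_{i\pm1}\le\pi$, and the volume is zero. We obtain nonnegative angles for $K$ whose volume is at least $\lim\mathcal V\ge\Vol(K)$. By Theorem~\ref{thm:SW}~(ii) they are the angles of the complete structure. So there is a single interval, it is of the last kind, and it contains $2,\dots,c-2$. By Theorem~\ref{thm:SW}~(i), $Y$ converges to the complete structure, and \eqref{eq:PQ} gives $X\to X^0$.\qed

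\section{The stevedore knot}\label{sec:C}
The following calculation is only a check, and is not used in the proofs. For $K=C(4,2)$ the framing monomial in Proposition~\ref{prop:sum} is $1$, and
\[
 X^0\approx(-1.40-0.33\i,\ -0.40-0.33\i,\ 0.28-0.48\i).
\]
This gives $V(0)\approx6.79+3.16\i$ and $2V''(0)\approx-1.83+2.57\i$. For the mirror image these become $-6.79+3.16\i$ and $1.83+2.57\i$. They agree with the representative of the complex volume and with the cusp shape in \cite[Appendix~C]{Mu3}. So for small $u>0$, Theorem~\ref{thm:main} proves the behavior that was observed there numerically.

\end{document}
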